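\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Connective constant for a weighted self-avoiding walk\\
among loops of negative weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glazman computed the connective constant of the self-avoiding walk with
integrable weights on the lattice of rhombi with angle
$\theta\in[\frac\pi3,\frac{2\pi}3]$. This walk is the case $n=0$ of the loop
$O(n)$ model. We extend his theorem to every $n\in[-2,0]$. For $n\in[-2,0)$ we
also show that the integrable point is the first singularity of the free energy.
The case $\theta=\frac\pi3$ proves Nienhuis' formula $1/\sqrt{2+\sqrt{2-n}}$ for
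the critical point of the honeycomb lattice in this range of $n$. For
$n\in(0,1]$ we obtain one half of the statement: correlations do not decay
exponentially at the integrable point.
\end{abstract}

\section{Introduction}

In 1982, B.~Nienhuis~\cite{N82} predicted that for $-2\le n\le2$ the loop $O(n)$
model on the honeycomb lattice is critical when the weight of an edge is
$1/\sqrt{2+\sqrt{2-n}}$. The case $n=1$ is the Ising model. The case $n=0$ is the
self-avoiding walk, and it was settled by H.~Duminil-Copin and
S.~Smirnov~\cite{DS}. A.~Glazman~\cite{Gl} extended their theorem to a family of
weighted walks on rhombi. The case $n=0$ has since been refined in several ways:
see~\cite{GM} for tilings whose angle varies from column to column, and
\cite{KP,O1} for the decay of the weight of bridges. For $n\in[1,2]$, macroscopic
loops at Nienhuis' point were found in~\cite{DGPS}. For $n<0$,
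T.~Helmuth~\cite{He} related the model to a walk with positive weights and
analysed it in high dimensions. We know of no earlier proof of the prediction for
any $n\in(-2,0)$. Here we prove it on the whole interval $[-2,0]$, for all the
angles treated in~\cite{Gl}.

Fix $\theta\in[\frac\pi3,\frac{2\pi}3]$. Let $\Lambda$ be the tiling of the plane
by translates of a rhombus with angles $\theta$ and $\pi-\theta$ and two vertical
sides. The rhombi form columns and rows. An \emph{arc} joins the midpoints of two
sides of a rhombus and meets these sides at right angles. It is a $\theta$-arc or
a $(\pi-\theta)$-arc if it goes around a corner with that angle, and it is
\emph{straight} otherwise. A \emph{walk} is a simple curve made of arcs which
passes to a new rhombus after each arc. A \emph{loop} is a closed curve of the
same kind, with no root and no orientation. The weight $\omega$ of a family of
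disjoint curves is a product over the rhombi, with factor
\begin{itemize}
\item $1$ for an empty rhombus,
\item $u_1$, $u_2$ or $v$ for a single $\theta$-arc, $(\pi-\theta)$-arc or
straight arc,
\item $w_1$ or $w_2$ for two $\theta$-arcs or two $(\pi-\theta)$-arcs.
\end{itemize}
For $s\in[0,\frac34]$ put
\[
n=-2\cos\tfrac{4\pi s}3,\qquad p=\tfrac{\pi s}3,\qquad \alpha=s\theta,\qquad
\beta=s(\pi-\theta),\qquad t=\sin2p\sin3p+\sin\alpha\sin\beta .
\]
The \emph{integrable weights}, found by Nienhuis~\cite{N90} (see also~\cite{IC}
and \cite[Section~5]{Gl}), are
\begin{equation}\label{weights}
\begin{gathered}
u_1=\frac{\sin2p\,\sin\beta}t,\qquad u_2=\frac{\sin2p\,\sin\alpha}t,\qquad
v=\frac{\sin\alpha\,\sin\beta}t,\\
w_1=\frac{\sin(2p-\alpha)\sin\beta}t,\qquad
w_2=\frac{\sin(2p-\beta)\sin\alpha}t .
\end{gathered}
\end{equation}
At $s=0$ they are defined by continuity. The values $s=0,\frac38,\frac12,\frac34$
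correspond to $n=-2,0,1,2$.

We give length $1$ to a $\theta$-arc, and arbitrary fixed positive integer
lengths to the two other kinds of arcs. We write $|\gamma|$ for the total length
and $\omega_x(\gamma)=x^{|\gamma|}\omega(\gamma)$. Thus $x=1$ is the integrable
point. A \emph{parallelogram} $\Omega$ is the intersection of finitely many
consecutive columns with finitely many consecutive rows. For a walk $\gamma$ in
$\Omega$ define
\[
Z_\Omega(x)=\sum_L n^{\#L}\omega_x(L),\qquad
Z_\Omega(\gamma;x)=\sum_{L\text{ disjoint from }\gamma}n^{\#L}\omega_x(L\cup\gamma),\qquad
Q_\Omega(\gamma;x)=\frac{Z_\Omega(\gamma;x)}{Z_\Omega(x)},
\]
where $L$ runs over the families of disjoint loops in $\Omega$. Each Taylor
coefficient of $Q_\Omega(\gamma;x)$ is constant for large $\Omega$, and the
limiting series is denoted by $Q_\Lambda(\gamma;x)$. Let $0$ be the midpoint of a
vertical side. The numbers $\tilde c_N$ are defined by the series of the
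susceptibility:
\[
\chi(x)=\sum_{\gamma\text{ starts at }0}Q_\Lambda(\gamma;x)
=\sum_{N\ge1}\tilde c_N\,u_1^N x^N .
\]
For $n=0$ we have $\tilde c_N=u_1^{-N}\sum_{|\gamma|=N}\omega(\gamma)$, the
quantity studied in~\cite{Gl}. Theorems~1.1 and~1.2 of that paper are the case
$n=0$ of our main result.

\begin{theorem}\label{thCC}
Let $n\in[-2,0]$ and $\theta\in[\frac\pi3,\frac{2\pi}3]$. For every choice of the
lengths, the numbers $\tilde c_N$ are positive and
\[
\lim_{N\to\infty}\sqrt[N]{\tilde c_N}=\frac1{u_1}
=\frac{\sin\pi s}{\sin s(\pi-\theta)}+\frac{\sin s\theta}{\sin\frac{2\pi s}3}.
\]
In particular, $\sum_{\gamma:0\to z}Q_\Lambda(\gamma;x)$ decays exponentially in
$|z|$ for $0<x<1$. Moreover, $\chi(1)=\infty$.
\end{theorem}

For $\theta=\frac\pi2$ the limit is $2.448\dots$ at $n=0$ and $\frac{11}4$ at
$n=-2$. When $n<0$, the loops themselves become critical at the same point.

\begin{theorem}\label{thZeros}
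Let $n\in[-2,0)$ and $\theta\in[\frac\pi3,\frac{2\pi}3]$.
\begin{enumerate}
\item No $Z_\Omega$ vanishes in the disc $|x|\le1$. The smallest positive zero of
$Z_\Omega$ tends to $1$ as $\Omega$ increases to $\Lambda$.
\item For $|x|<1$, the free energy per rhombus
$f(x)=\lim|\Omega|^{-1}\log Z_\Omega(x)$ exists, the limit being taken as both
sides of $\Omega$ tend to infinity. It is analytic in this disc and singular at
$x=1$.
\end{enumerate}
\end{theorem}

The lower bound in Theorem~\ref{thCC} comes from the following inequality, which
also holds for some positive $n$.

\begin{theorem}\label{thLower}
Let $n\in[-2,1]$ and $\theta\in[\frac\pi3,\frac{2\pi}3]$. For every parallelogram
$\Omega$ containing $0$ in its interior,
\[
\sum_{\gamma:0\to\partial\Omega}Q_\Omega(\gamma;1)\ge1 .
\]
\end{theorem}

For $n>0$ we do not prove that correlations decay exponentially when $x<1$, so
this part of the prediction is not settled here. See Section~\ref{secPositive}.

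\section{The honeycomb lattice and an outline of the proof}

If $\theta=\frac\pi3$, then \eqref{weights} gives $u_2=v=w_1=u_1^2$, $w_2=0$ and
$1/u_1=2\cos p=\sqrt{2+\sqrt{2-n}}$. Following~\cite{Gl}, cut each rhombus into
two equilateral triangles, and give length $2$ to the straight arcs and the
$\frac{2\pi}3$-arcs. Then $Z_\Omega(x)$ is the partition function of the loop
$O(n)$ model on the honeycomb lattice with edge weight $u_1x$.

\begin{corollary}
For $n\in[-2,0)$, the high-temperature series of the free energy of the honeycomb
loop $O(n)$ model has radius of convergence $1/\sqrt{2+\sqrt{2-n}}$, and the free
energy is singular at this edge weight. The coefficients $\tilde c_N$ of the
susceptibility satisfy $\sqrt[N]{\tilde c_N}\to\sqrt{2+\sqrt{2-n}}$.
\end{corollary}

\begin{remark}
In this case $\tilde c_N$ has a direct meaning \cite[Appendix~A]{He}, which we
will not use. Up to the convention at the endpoints, it counts nearest-neighbour
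walks of $N$ steps, with a factor $-n/2\in[0,1]$ for each loop removed by
chronological loop erasure. Loops of length two are forbidden.
\end{remark}

The proof of~\cite{DS,Gl} meets three obstacles when $n<0$. The partition
functions have terms of both signs. The weight of a walk depends on the domain.
Finally, widening a strip changes the weights of all walks in it, so the
inequality between arcs and bridges that gives $\chi(1)=\infty$ is no longer
available. We proceed as follows.

--- In Lemma~\ref{lemFlux} we prove the parafermionic identity for a walk that
may start inside the domain. For this, the loops around the starting point must
be given weight $2-n^2$.

--- The loops form a repulsive gas with negative activities. By the theory of
Shearer~\cite{Sh} and Scott and Sokal~\cite{SS}, the weights of walks are positive
and increase with the domain, up to the first zero of the partition function. In
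Lemma~\ref{lemPositive} we let $n$ decrease from $0$ and use the identity to show
that this zero stays beyond $x=1$.

--- The bridges define a threshold $x_*\ge1$. In
Lemmas~\ref{lemClusters}--\ref{lemLiminf} we show that it gives the growth rate
of $\tilde c_N$. We use the decomposition of Hammersley and Welsh~\cite{HW}, with
wide margins around the pieces to make room for the loops.

--- The inequality $2-n^2\ge n$ leads to Theorem~\ref{thLower}, and hence to
$x_*\le1$.

\section{Parafermionic observable with a source in the bulk}

Throughout this section $s\in[0,\frac34]$ and $x=1$. We need the following
properties of the weights, which are checked in the Appendix.

\begin{lemma}\label{lemWeights}
We have $u_1,u_2,v>0$, $\ 0\le w_1\le u_1^2$ and $0\le w_2\le u_2^2$. Moreover,
\begin{gather}
u_1e^{i\alpha}+v+u_2e^{-i\beta}=1,\label{id1}\\
u_1-w_1e^{i\alpha}=v\,e^{-i(2p-\alpha)},\qquad
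u_2-w_2e^{i\beta}=v\,e^{-i(2p-\beta)}.\label{id2}
\end{gather}
\end{lemma}

Let $W(\gamma)$ be the total angle through which a walk turns, left turns being
positive. Fix a parallelogram $\Omega$, a rhombus $r_0$ of $\Omega$, and the
midpoint $a$ of a side of $r_0$. For a loop $\ell$ in $\Omega$ put
\[
\nu(\ell)=
\begin{cases}
-\cos 6p&\text{if $\ell$ passes through $a$},\\
-2\cos 8p=2-n^2&\text{if $\ell$ surrounds $a$},\\
-2\cos4p=n&\text{otherwise},
\end{cases}
\qquad\qquad
Z^*_\Omega=\sum_L\omega(L)\prod_{\ell\in L}\nu(\ell).
\]
If $a\in\partial\Omega$, then $Z^*_\Omega=Z_\Omega(1)$.

\begin{lemma}\label{lemFlux}
We have
\begin{equation}\label{flux}
Z^*_\Omega=\sum_{\gamma:a\to\partial\Omega}\cos(sW(\gamma))\,Z_\Omega(\gamma;1),
\end{equation}
where the sum runs over the walks in $\Omega$ whose first arc lies in $r_0$.
\end{lemma}

For $a\in\partial\Omega$ this is the known contour identity for Smirnov's
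observable~\cite{Sm} with spin $1-s$; see \cite{IC,BBDDG,Gl}. Changing the weight
of the loops around a marked point is a familiar device in physics. For $n=0$,
nested loops of weight $2$ are studied in~\cite{O2}.

\begin{proof}
If $a\notin\partial\Omega$, cut $\Omega$ along the side containing $a$ and treat
the two lips of the cut as distinct boundary sides. A \emph{configuration} is a
walk $\gamma$ from $a$ starting in $r_0$, together with a family $L$ of loops
disjoint from it. We allow $\gamma$ to be trivial, and also to be \emph{closed},
that is, to end on the other lip. The configuration has weight
\[
\omega(\gamma\cup L)\,e^{isW(\gamma)}\prod_{\ell\in L}\nu(\ell).
\]
Suppose that $\gamma$ ends on a side of a rhombus $r$. We say that the
configuration \emph{leaves} $r$ if the last arc of $\gamma$ lies in $r$, and that
it \emph{enters} $r$ otherwise. In particular, the trivial walk enters $r_0$. We
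claim that for each $r$ the total weight entering $r$ equals the total weight
leaving $r$.

Group these configurations according to their arcs outside $r$. These arcs form
an initial piece of $\gamma$ from $a$ to a side $e_0$ of $r$, some loops that do
not visit $r$, and at most one \emph{outer piece} joining two other sides of $r$.
Label the sides $e_0,e_1,e_2,e_3$ counterclockwise. Replacing $\theta$ by
$\pi-\theta$ exchanges $\alpha$ with $\beta$, $u_1$ with $u_2$ and $w_1$ with
$w_2$. So we may assume that the arc from $e_0$ to $e_3$ turns by $\theta$ and the
arc from $e_0$ to $e_1$ by $-(\pi-\theta)$. In each group we compute the entering
weight minus the leaving weight, omitting the factor that is common to the group.

If there is no outer piece, the walk stops at $e_0$ or makes one more step. We
get $1-u_1e^{i\alpha}-v-u_2e^{-i\beta}$, which is $0$ by~\eqref{id1}.

Suppose that the outer piece goes from $e_1$ to $e_2$ or to $e_3$. Close it into a
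loop $\ell$ by an arc in $r$. This loop has winding $2\pi\varepsilon$ with
$\varepsilon=\pm1$, and the midpoint of $e_0$ lies on its right. The initial piece
joins this midpoint to $a$ without meeting $\ell$. Hence $\ell$ surrounds $a$
exactly when $\varepsilon=-1$. With $q=e^{2\pi is\varepsilon}=e^{6ip\varepsilon}$
and $\nu=\nu(\ell)$, in both cases
\begin{equation}\label{loopweight}
\nu+qe^{-2ip}+q^{-1}e^{2ip}=0 .
\end{equation}

\emph{The outer piece goes from $e_1$ to $e_2$.} Its winding is
$2\pi\varepsilon-\theta$, and the group has five members. In two of them $\ell$ is
present and the walk stops at $e_0$ or goes on to $e_3$. In two others the walk
goes to $e_1$, follows the outer piece, and stops at $e_2$ or goes on to $e_3$. In
the last one it goes to $e_2$, follows the outer piece backwards, and stops at
$e_1$. Using \eqref{id2}, its complex conjugate, and $\alpha+\beta=3p$, we get
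\[
\nu(u_1-w_1e^{i\alpha})+qe^{-i\alpha-i\beta}(u_2-w_2e^{-i\beta})+q^{-1}e^{i\alpha}v
=v\,e^{-i(2p-\alpha)}\bigl(\nu+qe^{-2ip}+q^{-1}e^{2ip}\bigr).
\]

\emph{The outer piece goes from $e_1$ to $e_3$.} Its winding is $2\pi\varepsilon$.
Either $\ell$ is present and the walk stops at $e_0$, or the walk follows the
outer piece in one of the two directions and then stops or goes on to $e_2$. We
get
\[
\nu v+qe^{-i\beta}(u_2-w_2e^{i\beta})+q^{-1}e^{i\alpha}(u_1-w_1e^{-i\alpha})
=v\bigl(\nu+qe^{-2ip}+q^{-1}e^{2ip}\bigr).
\]

Both expressions vanish by~\eqref{loopweight}. An outer piece joining $e_2$ and
$e_3$ is the mirror image of the first case; the reflection conjugates the phases
and exchanges $\theta$ with $\pi-\theta$. The claim follows.

Now sum over $r$. A configuration whose walk ends on an interior side leaves one
rhombus and enters another, so it cancels. Thus the total weight of the
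configurations with a trivial walk equals that of the configurations whose walk
is closed or ends on $\partial\Omega$. Closed walks are in bijection with loops
through $a$, and have winding $\pm2\pi$. Take real parts and move the closed walks
to the left-hand side, which then becomes $Z_\Omega^*$. Finally, if $\gamma$ joins
$a$ to $\partial\Omega$, no loop of $L$ surrounds $a$, so all loops have
weight~$n$.
\end{proof}

\section{Proofs of Theorems~\ref{thCC}--\ref{thLower}}

For a loop $\ell$ and a walk or loop $\eta$, put $J(\ell,\eta)=0$ if they share a
midpoint or cross. Otherwise, each rhombus visited by both contains two
$\theta$-arcs or two $(\pi-\theta)$-arcs. We then let $J(\ell,\eta)$ be the product
over these rhombi of $w_1/u_1^2$ or $w_2/u_2^2$, respectively. By
Lemma~\ref{lemWeights}, $0\le J\le1$. Note that $J(\ell,\eta)=1$ when $\ell$ and
$\eta$ have no common rhombus, and that $J(\ell,\eta)$ is the product of
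$J(\ell,\cdot)$ over the arcs of $\eta$. Consider the polynomial
\[
\Xi_\Omega(z)=\sum_{L}\ \prod_{\ell\in L}z_\ell\prod_{\{\ell,\ell'\}\subset L}J(\ell,\ell'),
\]
where $L$ runs over all sets of loops in $\Omega$. Its value at
$z_\ell=n\omega_x(\ell)$ is $Z_\Omega(x)$. Its value at
$z_\ell=n\omega_x(\ell)J(\ell,\gamma)$ is $Z_\Omega(\gamma;x)/\omega_x(\gamma)$.

We use the Mayer expansion and its sign property \cite[Section~2.2]{SS}. As formal
power series,
\[
\log\Xi_\Omega(z)=\sum_{k\ge1}\ \sum_{C=(\ell_1,\dots,\ell_k)}\varphi(C)\,z_{\ell_1}\cdots z_{\ell_k},
\qquad
\varphi(C)=\frac1{k!}\sum_{G}\prod_{ij\in G}\bigl(J(\ell_i,\ell_j)-1\bigr),
\]
where $G$ runs over the connected graphs on $\{1,\dots,k\}$. Since $0\le J\le1$,
one has $(-1)^{k-1}\varphi(C)\ge0$. We call $C$ a \emph{cluster} if
$\varphi(C)\neq0$. The rhombi visited by a cluster form a connected set. The
stabilisation of coefficients stated in the Introduction follows from this.

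Assume from now on that $n\in[-2,0]$, unless stated otherwise. Put
\[
|C|=\sum_j|\ell_j|,\qquad J(C,\eta)=\prod_jJ(\ell_j,\eta),\qquad
m_x(C)=|\varphi(C)|\prod_j|n|\,\omega_x(\ell_j).
\]
Then
\begin{equation}\label{mayer}
Z_\Omega(x)=\exp\Bigl(-\sum_{C\subset\Omega}m_x(C)\Bigr),\qquad
Q_\Omega(\gamma;x)=\omega_x(\gamma)\exp\Bigl(\sum_{C\subset\Omega}m_x(C)\bigl(1-J(C,\gamma)\bigr)\Bigr).
\end{equation}
So $Q_\Omega(\gamma;x)$ is a series in $x$ with non-negative coefficients, and these
increase with $\Omega$. A formula of this kind also underlies~\cite{He}. We use it
to define $Q_\Omega(\gamma;x)\in[0,\infty]$ for all $x>0$, and also when $\Omega$ is
a strip or the whole of $\Lambda$.

For a parallelogram $\Omega$, let $\rho(\Omega)\in(0,\infty]$ be the smallest modulus
of a zero of $Z_\Omega$. Then, for $x>0$,
\begin{equation}\label{rho}
\sum_{C\subset\Omega}m_x(C)<\infty\quad\Longleftrightarrow\quad x<\rho(\Omega).
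\end{equation}
Indeed, $\log Z_\Omega$ is analytic in the disc of radius $\rho(\Omega)$. Conversely,
if the sum is finite, then $|Z_\Omega(y)|\ge Z_\Omega(x)>0$ for all complex $y$ with
$|y|\le x$. It follows that $\rho(\Omega)$ is non-increasing in $\Omega$ and is
itself a zero of $Z_\Omega$ when it is finite. For $x<\rho(\Omega)$ the Mayer
expansion converges absolutely. So \eqref{mayer} holds as an equality of numbers,
and
\begin{equation}\label{polydisc}
\Xi_\Omega(z)>0\quad\text{for all real $z$ with }|z_\ell|\le|n|\,\omega_x(\ell).
\end{equation}

\begin{lemma}\label{lemPositive}
For every parallelogram $\Omega$ we have $\rho(\Omega)>1$.
\end{lemma}

\begin{proof}
We prove this for all $s\in[0,\frac38]$ at once, by induction on the number of
rows. A single row contains no loop. Let $\Omega$ have $T$ columns and at least
two rows, and let $\Omega'$ be $\Omega$ without its top row. Let $\gamma_0$ cross
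the top row from left to right by straight arcs. A loop in $\Omega$ that visits
the top row crosses a vertical side in it. Thus
\begin{equation}\label{toprow}
J(\ell,\gamma_0)=1\ \text{ if }\ell\subset\Omega',\qquad
J(\ell,\gamma_0)=0\ \text{ for all other loops $\ell$ in $\Omega$}.
\end{equation}
In particular, $Z_\Omega(\gamma_0;1)=v^TZ_{\Omega'}(1)$.

Let $I$ be the set of $s\in[0,\frac38]$ for which $\rho(\Omega)>1$. It is open in
$[0,\frac38]$, and it contains $\frac38$ because $Z_\Omega=1$ when $n=0$. Take
$s\in I$ and apply \eqref{flux} with $a$ the starting point of $\gamma_0$. A walk
between two boundary points of a parallelogram has $|W|\le\pi$, so
$\cos(sW)>0$. Also $Z_\Omega(\gamma;1)\ge0$ by~\eqref{polydisc}. Keeping only
$\gamma_0$, we obtain
\[
|Z_\Omega(y)|\ge Z_\Omega(1)\ge v^TZ_{\Omega'}(1)\qquad\text{for all }|y|\le1 .
\]
The right-hand side is continuous in $s$, and it is positive on $[0,\frac38]$ by
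the induction hypothesis. Hence $I$ is closed, and $I=[0,\frac38]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thLower}]
Here $n\in[-2,1]$. Take $a=0$ in Lemma~\ref{lemFlux}. We have $\nu(\ell)\ge n$ for
every loop. Indeed, with $c=\cos2p\in[\frac12,1]$,
\[
2-n^2-n=(1-n)(2+n)\ge0,\qquad -\cos6p-n=(2c-1)(2+c-2c^2)\ge0 .
\]
Expand the polynomial $\Xi_\Omega$ around the point $(n\omega(\ell))_\ell$:
\[
Z^*_\Omega=\sum_L\ \prod_{\ell\in L}(\nu(\ell)-n)\,\omega(\ell)
\prod_{\{\ell,\ell'\}\subset L}J(\ell,\ell')\cdot\Xi_\Omega(z^L),
\qquad z^L_\eta=n\,\omega(\eta)\prod_{\ell\in L}J(\eta,\ell).
\]
Each $\Xi_\Omega(z^L)$ is positive. This is clear for $n\ge0$, and for $n<0$ it
follows from \eqref{polydisc} and Lemma~\ref{lemPositive}. For the same reason
$Z_\Omega(\gamma;1)\ge0$. Keeping only $L=\emptyset$ and using~\eqref{flux}, we get
\[
0<Z_\Omega(1)\le Z_\Omega^*\le\sum_{\gamma:0\to\partial\Omega}Z_\Omega(\gamma;1).\qedhere
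\]
\end{proof}

We return to $n\in[-2,0]$. Let $S_T$ be the strip formed by the first $T$ columns
to the right of $0$. A \emph{bridge} is a walk in $S_T$ from $0$ to the right side
of $S_T$. Put
\[
B_T(x)=\sum_{\gamma\text{ bridge in }S_T}Q_{S_T}(\gamma;x)=\sum_{N\ge1}b_{N,T}\,x^N,
\qquad x_*=\inf_{N,T}\,b_{N,T}^{-1/N}<\infty .
\]
Thus $b_{N,T}\le x_*^{-N}$. Apply \eqref{flux} with $a=0$ to a parallelogram
$\Omega\subset S_T$ that has $T$ columns and contains $0$. All terms are
non-negative by Lemma~\ref{lemPositive}, and bridges have winding $0$. Dividing by
$Z_\Omega(1)$ and letting $\Omega$ increase to $S_T$ gives $B_T(1)\le1$. Therefore
\begin{equation}\label{xstar}
x_*\ge1 .
\end{equation}

\begin{lemma}\label{lemClusters}
Let $0<x<x_*$. Then $\rho(\Omega)>x$ for every parallelogram $\Omega$. Moreover, for
any rhombus $r$ of $\Lambda$,
\[
M(x):=\sum_{C\text{ visits }r}m_x(C)<\infty .
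\]
\end{lemma}

\begin{proof}
With the notation of~\eqref{toprow},
\[
\sum_{C\subset\Omega}m_x(C)=\sum_{C\subset\Omega'}m_x(C)
+\log\frac{Q_\Omega(\gamma_0;x)}{\omega_x(\gamma_0)} .
\]
The walk $\gamma_0$ is a translate of a bridge, so
$Q_\Omega(\gamma_0;x)\le B_T(x)\le\sum_N(x/x_*)^N<\infty$. The first assertion
follows from \eqref{rho} by induction on the number of rows.

Let $e$ be a midpoint. At most one loop of a configuration passes through $e$.
Splitting $Z_\Omega$ according to this loop, and dividing by the partition function
of the loops that avoid $e$, we find that for $0<y<\rho(\Omega)$
\begin{equation}\label{polygons}
\exp\Bigl(-\sum_{C\subset\Omega,\ C\ni e}m_y(C)\Bigr)=1-P(y),
\end{equation}
where
\[
P(y)=|n|\sum_{\ell\subset\Omega,\ \ell\ni e}\omega_y(\ell)
\exp\Bigl(\sum_{C\subset\Omega,\ C\not\ni e}m_y(C)\bigl(1-J(C,\ell)\bigr)\Bigr).
\]
In particular $P(y)<1$. The series $P$ has non-negative coefficients and no
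constant term. So for $x<y<x_*$ we get $P(x)\le x/y$, uniformly in $\Omega$. A
cluster that visits $r$ passes through one of its four midpoints. Hence
$M(x)\le-4\log(1-x/y)$.
\end{proof}

\begin{lemma}\label{lemHW}
If $0<x<x_*$, then $\chi(x)<\infty$.
\end{lemma}

\begin{proof}
Cut a walk $\gamma$ at a midpoint into $\gamma_1$ and $\gamma_2$. Then
$\omega(\gamma)\le\omega(\gamma_1)\omega(\gamma_2)$ by Lemma~\ref{lemWeights}, and
$J(C,\gamma)=J(C,\gamma_1)J(C,\gamma_2)$. As $1-JJ'\le(1-J)+(1-J')$ on $[0,1]^2$,
formula~\eqref{mayer} gives
\begin{equation}\label{submult}
Q_\Lambda(\gamma;x)\le Q_\Lambda(\gamma_1;x)\,Q_\Lambda(\gamma_2;x).
\end{equation}

Define the \emph{level} of a midpoint as its horizontal coordinate, measured in
columns. Vertical sides have integer levels and the other sides have half-integer
levels. Call a walk \emph{spanning} if its level is minimal at one endpoint and
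maximal at the other. Its \emph{width} is the difference between these two levels,
and is at most its length.

We decompose a walk of length $N$ as in~\cite{HW}. Cut it at a midpoint of minimal
level, and follow each of the two parts away from this point. Cut the part at its
last midpoint of maximal level, cut the rest at its last midpoint of minimal
level, and continue alternately. All pieces are spanning. Within each part, the
widths are multiples of $\frac12$ and decrease strictly from the second piece on.
So there are at most $8\sqrt N$ pieces in total.

Let $\sigma_N$ be the sum of $Q_\Lambda(\gamma;x)$ over the oriented spanning walks
of length $N$, up to translation. We will show that $\sigma_N\le A_0\kappa^N$ for
some $\kappa<1$ and $A_0\ge1$. Then \eqref{submult} gives
\[
\sum_{|\gamma|=N}Q_\Lambda(\gamma;x)\le\sum_{k\le8\sqrt N}(NA_0)^k\kappa^N,
\]
and this is summable in $N$.

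By Lemma~\ref{lemClusters}, we can choose an integer $K$ such that
\[
\delta:=\sum_{C\text{ visits }r,\ |C|\ge K}m_x(C)\qquad\text{satisfies}\qquad
e^{\delta}x<x_* .
\]
Below, $A$ denotes constants that may depend on $x$ and $K$ but not on $N$. Walks
with a single arc contribute a finite amount and can be ignored. So let $\gamma$
be a spanning walk of length $N$ with at least two arcs. At the cost of a factor
$2$, assume that it goes from its minimal to its maximal level.

Suppose that $\gamma$ ends at a half-integer level. Then it does not use the right
side of its last rhombus, and so this rhombus contains no second arc. Replace the
last arc by the arc that has the same starting point and ends on the right side.
Do the symmetric operation at the beginning of $\gamma$, if needed. Then prolong
both ends by $K$ straight arcs. The result $\gamma'$ is a translate of a bridge in
a strip $S$ of width at most $N+2K+1$. At most nine walks $\gamma$ give the same
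$\gamma'$, and
\[
\omega_x(\gamma)\le A\,\omega_x(\gamma'),\qquad|\gamma'|\ge N-A .
\]
We split the clusters with $J(C,\gamma)<1$ into three classes.
\begin{itemize}
\item Clusters that visit a rhombus in which an arc was replaced have total weight
at most $2M(x)$.
\item A cluster not contained in $S$ visits one of the at most $N$ rhombi of
$\gamma$ and crosses $K$ columns. Such clusters have total weight at most
$N\delta$.
\item Every other cluster lies in $S$ and satisfies $J(C,\gamma')\le J(C,\gamma)$.
\end{itemize}
Hence $Q_\Lambda(\gamma;x)\le Ae^{N\delta}Q_S(\gamma';x)$. The series
$Q_S(\gamma';\cdot)$ has no terms of degree less than $|\gamma'|$. Therefore
\[
\sigma_N\le Ae^{N\delta}\sum_{T\le N+2K+1}\ \sum_{j\ge N-A}b_{j,T}\,x^j
\le AN\,\bigl(e^\delta x/x_*\bigr)^N ,
\]
which gives the required bound.
\end{proof}

\begin{lemma}\label{lemLiminf}
We have $\tilde c_N\ge1$ for all $N$, and
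$\liminf_N\sqrt[N]{\tilde c_Nu_1^N}\ge1/x_*$.
\end{lemma}

\begin{proof}
Concatenate $k$ bridges of width $T$, and keep in \eqref{mayer} only the clusters
that lie in one of the $k$ strips. Since all coefficients are non-negative,
\begin{equation}\label{supermult}
b_{kN,kT}\ge b_{N,T}^{\,k}.
\end{equation}
From any vertical side there is a staircase of $j$ consecutive $\theta$-arcs going
to the right. It has length $j$ and weight $u_1^j$, so $\tilde c_j\ge1$. Appending
it to a bridge gives
\[
\tilde c_{kN+j}\,u_1^{kN+j}\ge b_{N,T}^{\,k}\,u_1^j\qquad(0\le j<N).
\]
Let $k\to\infty$, and then take the supremum over $N$ and $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thCC}]
By Lemmas~\ref{lemHW} and~\ref{lemLiminf}, $\sqrt[N]{\tilde c_Nu_1^N}$ converges to
$1/x_*$. Apply Theorem~\ref{thLower} to a sequence of nested parallelograms with
disjoint boundaries. Since $Q_\Omega\le Q_\Lambda$, we get $\chi(1)=\infty$. So
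$x_*\le1$ by Lemma~\ref{lemHW}, and $x_*=1$ by~\eqref{xstar}. Finally, let
$x<y<1$, and let $d(z)$ be the minimal length of a walk from $0$ to $z$. Then
$\sum_{\gamma:0\to z}Q_\Lambda(\gamma;x)\le(x/y)^{d(z)}\chi(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thZeros}]
By Lemma~\ref{lemPositive}, the first part follows once we show that
$\inf_\Omega\rho(\Omega)\le1$. Suppose that $\rho(\Omega)>x>1$ for all $\Omega$. We
will close bridges into loops, in the spirit of~\cite{Ha}.

As $x>x_*$, we have $b_{N,T}x^N>1$ for some $N$ and $T$. By~\eqref{supermult},
$b_{kN,kT}x^{kN}$ grows exponentially in $k$, while the bridges contributing to it
have at most $2kN+1$ possible endpoints. So there are a strip and a point $z$ on
its right side such that the bridges ending at $z$ have total weight larger
than~$1$. By monotone convergence, there is a parallelogram $R$, with $0$ on its
left side and $z$ on its right side, such that
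\[
g:=\sum_{\gamma:0\to z,\ \gamma\subset R}Q_R(\gamma;x)>1 .
\]
Consider the chain $R,\,R+z,\,\dots,\,R+(k-1)z$, and a copy of it shifted upwards by
more than the height of $R$. Choose a translated walk from $0$ to $z$ in each of
these $2k$ parallelograms. Join the two left ends by a fixed path in the adjacent
column, and do the same for the two right ends. This produces distinct loops
through $0$. The clusters inside the $2k$ parallelograms do not pass through $0$.
So for $e=0$ and $\Omega$ large, the function $P$ in \eqref{polygons} satisfies
$P(x)\ge c\,g^{2k}$, where $c>0$ does not depend on $k$. Here we used $n\ne0$. For
large $k$ this contradicts $P(x)<1$.

For the second part, let $h(C)\le|C|$ be the number of rhombi visited by $C$. Then
\[
\log Z_\Omega(x)=-\sum_{r\subset\Omega}\ \sum_{C\subset\Omega,\ C\text{ visits }r}\frac{m_x(C)}{h(C)} .
\]
For $|x|<1$ we have $M(|x|)<\infty$ by Lemma~\ref{lemClusters}. Hence the limit $f$
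exists and
\[
f(x)=-\sum_{C\text{ visits }r}\frac{m_x(C)}{h(C)}
\]
is analytic in the unit disc. If this series converged at some $x>1$, we would have
$M(y)<\infty$ for $1<y<x$. By \eqref{rho} this gives $\rho(\Omega)>y$ for all
$\Omega$, contrary to the first part. So the radius of convergence is $1$. All
coefficients have the same sign, and Pringsheim's theorem shows that $x=1$ is a
singular point.
\end{proof}

\section{Positive loop weights}\label{secPositive}

For $n\in(0,1]$, Theorem~\ref{thLower} rules out any exponential bound on
$\sum_{\gamma:0\to z}Q_\Omega(\gamma;1)$ that is uniform in $\Omega$. For
$n\in[1,2]$ a similar conclusion follows from the identity with a source on the
boundary, which is also an ingredient of~\cite{DGPS}. Indeed, let $a$ be on the
left side of $\Omega$. Walks that return to this side have the coefficient
$\cos\pi s\le0$ in~\eqref{flux}. So the sum of $Q_\Omega(\gamma;1)$ over the walks
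from $a$ to the three other sides is at least $1$. Thus, for every $n\in[-2,2]$
and $\theta\in[\frac\pi3,\frac{2\pi}3]$, there is no uniform exponential decay at
the integrable point.

To locate the transition for $n>0$, one would also need exponential decay for all
$x<1$. Our method does not give this. For $n>0$ the terms of the Mayer expansion
alternate in sign, and we lose both \eqref{submult} and the monotonicity of
$Q_\Omega$ in $\Omega$. We make no claim for $n<-2$ either; there the inequality
$2-n^2\ge n$ fails.

\appendix
\section{Appendix}

\subsection*{Computations in Lemma~\ref{lemWeights}}

Let $s>0$, so that $0<p\le\frac\pi4$. We have $\alpha,\beta\in[p,2p]$ and
$\alpha+\beta=3p$. Hence $t,u_1,u_2,v$ are positive and $w_1,w_2$ are non-negative.
As $s\to0$, the ratio $t/s^2$ tends to $\frac{2\pi^2}3+\theta(\pi-\theta)$, and
$u_1,u_2,v$ have positive limits. So the case $s=0$ follows by continuity.

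The left-hand side of \eqref{id1} has zero imaginary part, and its real part is
$(\sin2p\,\sin(\alpha+\beta)+\sin\alpha\sin\beta)/t=1$. The first identity in
\eqref{id2} is
\[
\sin2p=\sin(2p-\alpha)\,e^{i\alpha}+\sin\alpha\;e^{-i(2p-\alpha)}
\]
multiplied by $\sin\beta/t$. The second one is symmetric.

For the inequalities, the product-to-sum formulas give
\[
t=2\cos p\,\sin^22p+\sin(2p-\beta)\sin(\beta-p),\qquad
\sin\beta-2\cos p\,\sin(\beta-p)=\sin(2p-\beta).
\]
Since $2p-\alpha=\beta-p$, we obtain
\[
u_1^2-w_1=\frac{\sin\beta}{t^2}\Bigl(\sin\beta\,\sin^22p-t\sin(\beta-p)\Bigr)
=\frac{\sin\beta\,\sin(2p-\beta)}{t^2}\Bigl(\sin^22p-\sin^2(\beta-p)\Bigr)\ge0 .
\]
Exchanging $\alpha$ and $\beta$ gives $u_2^2\ge w_2$.

\end{document}
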